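\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,algorithm,algpseudocode,xspace,thm-restate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\congest}{\textsc{Congest}\xspace}
\newcommand{\tO}{\tilde{O}}
\newcommand{\eps}{\epsilon}
\newcommand{\LP}{\mathsf{LP}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\cov}{\mathsf{Cov}}
\newcommand{\cut}{\mathsf{Cut}}
\newcommand{\sketch}{\mathsf{Sketch}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\sd}{\mathbin{\triangle}}

\title{A Constant Approximation of Minimum Cost $k$-Edge-Connected\\
Spanning Subgraph in Nearly Optimal Distributed Time}
\author{Claude}
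\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the minimum-cost $k$-edge-connected spanning subgraph ($k$-ECSS) problem, we look for the cheapest subgraph that survives any $k-1$ edge failures. For $k\ge 3$, the best known sublinear-time algorithm in the \congest model, due to Dory and Ghaffari, gives an $O(\log n\log k)$-approximation in $\tO(k(D+k\sqrt n))$ rounds on $n$-vertex networks of diameter $D$. They asked whether a constant approximation is possible in similar time.

We give a randomized $O(1)$-approximation that takes $\tO(D+\sqrt n)$ rounds for \emph{every} $k$. Neither the ratio nor the time depends on $k$. The time matches the known lower bound up to polylogarithmic factors, for all $k$ in multigraphs and for polylogarithmic $k$ in simple graphs.

The algorithm repeatedly solves the cut relaxation and buys edges independently at random. Its analysis rests on a new rounding lemma: one sample of constant relative cost reduces the expected value of the remaining relaxation by a constant factor. We then show how to solve the relaxation within a factor $1+\eps$ in $\tO(D+\sqrt n)$ rounds. The rounding lemma also yields a constant approximation with nearly linear work and polylogarithmic depth, again for every $k$.
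\end{abstract}

\tableofcontents
\newpage

\section{Introduction}

A network is $k$-edge-connected if no set of fewer than $k$ links disconnects it. Given a $k$-edge-connected graph $G=(V,E)$ with edge costs $c_e$, the \emph{minimum-cost $k$-edge-connected spanning subgraph} ($k$-ECSS) problem asks for the cheapest set of edges that still has this property. It is the basic model for designing a fault-tolerant backbone. For $k=1$ it is the minimum spanning tree (MST) problem, and for $k\ge2$ it is NP-hard.

\paragraph{Centralized Algorithms.}
Khuller and Vishkin~\cite{KV94} obtained a $2$-approximation by packing arborescences, and Jain~\cite{Jai01} obtained the same ratio by iterative rounding. For graphs with $m$ edges, Chalermsook et al.~\cite{CHN22} gave a $(2+\eps)$-approximation in $\tO(m+k^2n^{1.5})$ time, and Zhou~\cite{Zho26} recently gave a $2$-approximation in $\tO(km+k^4n)$ time. The linear programming relaxation can be approximated faster, in nearly linear time~\cite{CHN22} and even in polylogarithmic depth~\cite{KWY25}. The bottleneck is the rounding step.

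\paragraph{Distributed Algorithms.}
We work in the \congest model. The input graph is also the communication network, and in each synchronous round every edge carries $O(\log n)$ bits in each direction. A vertex starts with the costs of its incident edges and must decide which of them to keep. We write $n$ for the number of vertices and $D$ for the hop diameter. The following is known.
\begin{itemize}
\item \textbf{Unit costs.} Sparse connectivity certificates give a $(2+\eps)$-approximation in polylogarithmic time~\cite{BEG22}.
\item \textbf{General costs, $k=1$.} An MST can be found in $\tO(D+\sqrt n)$ rounds~\cite{KP98}.
\item \textbf{General costs, $k=2$.} There is a $3$-approximation in $O(n)$ rounds~\cite{CD20} and a $(5+\eps)$-approximation in $\tO(D+\sqrt n)$ rounds~\cite{DG19}.
\item \textbf{General costs, $k\ge3$.} After the algorithms of Shadeh~\cite{Sha09} and Dory~\cite{Dor18}, which need at least linear time, Dory and Ghaffari~\cite{DG23} gave an $O(\log n\log k)$-approximation in $\tO(k(D+k\sqrt n))$ rounds. To our knowledge this has not been improved.
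\end{itemize}
The algorithm of~\cite{DG23} raises the connectivity one unit at a time and solves a set cover instance for each unit. This costs a factor $k$ in time and a factor $\log n\log k$ in the ratio. Its representation of the minimum cuts costs another factor $k$, so the time bound is no longer sublinear once $k\ge n^{1/4}$. Dory and Ghaffari left open whether a constant ratio can be achieved in similar time. We consider a stronger form of their question.

\begin{question}\label{q:main}
Can $k$-ECSS be approximated within a constant factor, for every $k$, in essentially the time needed to compute one MST?
\end{question}

\subsection{Our Results}

The answer is yes. As in~\cite{DG23}, costs are nonnegative integers bounded by a polynomial in $n$. We allow parallel edges, as long as the number of edges is polynomial in $n$. The notation $\tO(\cdot)$ hides only powers of $\log n$. An event holds with high probability (w.h.p.) if it fails with probability at most $n^{-c}$, for a constant $c$ of our choice.

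\begin{restatable}{theorem}{mainThm}\label{thm:main}
For every $k\ge1$, a randomized \congest algorithm finds, w.h.p.\ and in $\tO(D+\sqrt n)$ rounds, a $k$-edge-connected spanning subgraph whose cost is $O(1)$ times the optimum. The hidden constants do not depend on $k$.
\end{restatable}

\paragraph{Remark on the time complexity.}
Any polynomial approximation requires $\tilde\Omega(D+\sqrt n)$ rounds in multigraphs and $\tilde\Omega(D+\sqrt{n/k})$ rounds in simple graphs~\cite[Appendix A]{DG23}. Theorem~\ref{thm:main} is therefore nearly optimal for all $k$ in multigraphs, and for polylogarithmic $k$ in simple graphs. It also supersedes the bicriteria result of~\cite{DG23}, which reaches connectivity $(1-o(1))k$ with ratio $O(\log n\log\log n)$ in $\tO(k(D+\sqrt n))$ rounds.

\paragraph{Remark on the approximation ratio.}
The ratio holds against the linear programming relaxation. The constant we prove is large (it is below $10^5$), and we have not tried to optimize it. For $k=2$, the ratio of~\cite{DG19} remains better. Table~\ref{tab} compares the results.

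\begin{table}[h]
\centering
\begin{tabular}{|l|l|l|l|}
\hline
Reference & Range of $k$ & Ratio & Rounds\\
\hline
Kutten and Peleg~\cite{KP98} & $k=1$ & $1$ & $\tO(D+\sqrt n)$\\
Dory and Ghaffari~\cite{DG19} & $k=2$ & $5+\eps$ & $\tO(D+\sqrt n)$\\
Shadeh~\cite{Sha09} & all & $O(\log k)$ & $O(knD)$\\
Dory~\cite{Dor18} & all & $O(k\log n)$ & $\tO(kn)$\\
Dory and Ghaffari~\cite{DG23} & all & $O(\log n\log k)$ & $\tO(k(D+k\sqrt n))$\\
\textbf{Theorem~\ref{thm:main}} & all & $O(1)$ & $\tO(D+\sqrt n)$\\
\hline
\end{tabular}
\caption{Distributed algorithms for $k$-ECSS with general costs.}\label{tab}
\end{table}

\paragraph{Remark on other models.}
Our rounding can be combined with the parallel solver of Koh, Weinstein and Yingchareonthawornchai~\cite{KWY25}. We are not aware of an earlier constant approximation that runs in nearly linear time for all $k$, even sequentially.

\begin{restatable}{corollary}{corPar}\label{cor:par}
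For every $k$, a randomized parallel algorithm computes an $O(1)$-approximation of $k$-ECSS w.h.p., with $\tO(m)$ work and polylogarithmic depth.
\end{restatable}

\subsection{Our Techniques}

We do not augment the connectivity unit by unit. We work with the relaxation for the final value of $k$ throughout, and the proof has two parts.
\begin{enumerate}
\item \textbf{Rounding by Repeated Sampling.} We solve the relaxation, buy each edge with probability proportional to its value, and repeat on the remaining problem. We prove that the expected optimum of the remaining problem decreases geometrically. Thus $O(\log n)$ iterations suffice, and together they cost only a constant times the first one.
\item \textbf{Solving the Relaxation by Counting Violated Cuts.} A multiplicative weights method reduces the relaxation to polylogarithmically many counting tasks. In each task, every edge estimates how many violated cuts of a given family contain it. We solve these tasks in time independent of $k$.
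\end{enumerate}

\subsection{Additional Related Work}

\noindent\textbf{Randomized Rounding.}
Karger~\cite{Kar99} applied independent sampling to network design. Solving the relaxation again after each random step is the iterative randomized rounding paradigm of Byrka et al.~\cite{BGRS13}. Our analysis adapts the peeling argument of quasi-uniform sampling, introduced by Varadarajan~\cite{Var10}, refined by Chan et al.~\cite{CGKS12}, and extended to multi-cover by Bansal and Pruhs~\cite{BP16}. It also uses the double sampling device familiar from $\eps$-nets~\cite{HW87}. The new points are the counting bound that makes these tools apply to cuts, and the resulting rounding lemma. The proof needs the requirement to be global. For a requirement between two terminals, independent rounding can leave an expensive repair problem~\cite[Appendix B]{HS26}.

\medskip\noindent\textbf{Fast Solvers for Cut Relaxations.}
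Our solver follows the multiplicative weights framework of~\cite{LN93,You01,Fle00,GK07}, which Chekuri and Quanrud~\cite{CQ17} combined with tree packings. We enforce the upper bounds $x_e\le1$ by truncating weights, as Chalermsook et al.~\cite{CHN22} do to implement knapsack cover inequalities~\cite{CFLP00}. From~\cite{KWY25} we take the idea of treating families of cuts in an order that lets posimodularity simplify the later ones. These solvers are sequential or use shared memory. Our contribution here is a \congest algorithm.

\medskip\noindent\textbf{Minimum Cut.}
We use Karger's reduction to $2$-respecting cuts~\cite{Kar00}, and the Monge and majority properties found by Mukhopadhyay and Nanongkai~\cite{MN20}. Dory et al.~\cite{DEMN21} and Ghaffari and Zuzic~\cite{GZ22} used these to find one minimum cut in $\tO(D+\sqrt n)$ rounds. We borrow their ideas of bounding the number of paths that a given path interacts with, and of treating non-adjacent paths separately. Unlike them, we must account for all cuts below a threshold. Counting the cuts through an edge with a linear sketch is an idea of~\cite{DG23}.

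\section{High-Level Description of the Algorithm}\label{sec:overview}

For $\emptyset\ne S\subsetneq V$, the \emph{cut} $\delta(S)$ is the set of edges with exactly one endpoint in $S$. For a vector $y$ and a set $A$ of edges, let $y(A)=\sum_{e\in A}y_e$. Let $H$ be the set of edges bought so far. It will always contain all edges of cost zero. A vector $x\in[0,1]^E$ is \emph{feasible for $H$} if $x_e=1$ for all $e\in H$ and $x(\delta(S))\ge k$ for every cut. Define
\[
\cost_H(x)=\sum_{e\notin H}c_ex_e,\qquad \LP(H)=\min\{\cost_H(x): x\text{ is feasible for }H\}.
\]
The value $\LP(H)$ is at most the optimum of $k$-ECSS. It is $0$ if $(V,H)$ is $k$-edge-connected. Otherwise it is at least $1$, because some cut needs a full unit from edges outside $H$.

\subsection{Rounding by Repeated Sampling}

Suppose that we buy each edge with probability $\min\{1,Cx_e\}$ for a constant $C$. A cut that lacks one edge may then remain deficient with constant probability. A union bound over the cuts would force $C=\Omega(\log n)$. We keep $C$ constant and show that the remaining deficiencies are cheap to repair fractionally.

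\begin{restatable}[Rounding]{lemma}{roundLem}\label{lem:round}
Let $x$ be feasible for $H$. Let $R$ contain each edge $e\notin H$ independently with probability $\min\{1,2000\,x_e\}$. Then $\Ex[\LP(H\cup R)]\le 0.9\cdot\cost_H(x)$.
\end{restatable}

To prove this, we start from $\frac45x$. The cuts that this vector fails to satisfy are near-minimum cuts, so each has at most two edges in a random tree from a tree packing, with constant probability. We cannot raise all edges of all deficient cuts, since one edge may lie in many cuts. Instead we split each cut into two \emph{half-cuts}, and show that any set $Y$ of edges meets the half-cuts of a tree in only $O(|Y|d)$ distinct sets of size at most $d$. This lets us raise a constant fraction of every deficient cut, while each particular edge is raised with small probability. The repair is fractional, so we can average it over the trees and lose only a constant. It appears only in the analysis.

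\subsection{Solving the Relaxation}

It remains to find $x$.

\begin{restatable}[Fractional Solution]{theorem}{lpThm}\label{thm:lp}
Fix a constant $\gamma>0$, and let $H$ contain all edges of cost zero. In $\tO(D+\sqrt n)$ rounds one can compute, w.h.p., a vector $x$ feasible for $H$ with $\cost_H(x)\le(1+\gamma)\LP(H)$. Both endpoints of $e$ learn $x_e$.
\end{restatable}

The solver maintains capacities on the edges and a threshold $\tau$. A cut is \emph{violated} if its capacity is less than $\tau$. Each edge raises its capacity at a rate given by the number of violated cuts through it, divided by its cost. These numbers may be approximate. The test for violation, however, is exact, since a cut with $k-1$ full edges has to be distinguished from one with $k$. A cut \emph{$2$-respects} a spanning tree if it contains at most two of its edges.

\begin{restatable}[Counting Violated Cuts]{theorem}{countThm}\label{thm:count}
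Let $T$ be a spanning tree of $G$ and let $\ell=\lceil\log_2n\rceil$. The cuts that $2$-respect $T$ can be partitioned into families $\F_0,\dots,\F_{\ell+1}$, depending only on $T$, with the following property. Suppose we are given positive integer capacities bounded by a polynomial in $n$, a threshold $\tau$, a constant $\eps>0$, and an index $i$ such that no cut in $\F_0,\dots,\F_{i-1}$ is violated. Let $N_e$ be the number of violated cuts in $\F_i$ that contain $e$. Then in $\tO(D+\sqrt n)$ rounds, w.h.p., both endpoints of every edge $e$ learn a value $\tilde N_e\in[(1-\eps)N_e,(1+\eps)N_e]$.
\end{restatable}

\paragraph{When $T$ is a path.}
Suppose that no violated cut has both of its tree edges in the same half of the path. Arrange the cuts with one edge in each half as a matrix. Posimodularity forces the violated entries to form a monotone staircase. After inspecting one column and three rows, we can recurse on two submatrices with disjoint rows and columns. If the two subpaths of a submatrix are adjacent in $G$, they can continue on their own. If they are not, the submatrix is so simple that no further recursion is needed.

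\paragraph{A general spanning tree.}
We decompose $T$ into heavy paths and first treat the pairs of edges within each path. The other violated pairs are confined to a collection of matrices of the same kind, and each vertex takes part in only polylogarithmically many of them.

\section{Discussion}

Three questions remain. The first is whether the ratio can be brought close to the centralized value of $2$ in $\tO(D+\sqrt n)$ rounds. The second, raised in~\cite{DG23}, is whether randomness can be avoided. We use it in the rounding, in the tree packing and in the sketches. The third concerns simple graphs and large $k$, where a factor of about $\sqrt k$ separates our time bound from the lower bound.

\section*{Roadmap}
Section~\ref{sec:prelim} collects standard tools. Section~\ref{sec:round} proves the rounding lemma and reduces $k$-ECSS to its relaxation. Section~\ref{sec:lp} reduces the relaxation to counting. Section~\ref{sec:structure} describes the structure of violated cuts, and Section~\ref{sec:count} uses it to count them and completes the proofs. Appendix~\ref{app} contains the proofs omitted from Section~\ref{sec:prelim}.

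\section{Preliminaries}\label{sec:prelim}

\subsection{Cover Values and 2-respecting Cuts}

Let $T$ be a rooted spanning tree. We identify each tree edge with its lower endpoint $t$, and write $T_t$ for the vertex set of the subtree of $t$. An edge \emph{covers} $t$ if it belongs to $E_t=\delta(T_t)$. A cut is determined by the tree edges it contains. The cut whose only tree edge is $t$ is $E_t$. The cut whose tree edges are $a$ and $b$ is $\delta(T_a\sd T_b)=E_a\sd E_b$, and we refer to it as $\{a,b\}$.

For capacities $\omega$, put $\cov(a)=\omega(E_a)$, $\cov(a,b)=\omega(E_a\cap E_b)$ and $\cut(a,b)=\omega(E_a\sd E_b)$. Then $\cut(a,a)=0$ and
\begin{equation}\label{eq:cut}
\cut(a,b)=\cov(a)+\cov(b)-2\cov(a,b).
\end{equation}

We use the fractional form of the tree packing theorem, and a distributed version of Karger's construction.

\begin{theorem}[\cite{NW61,Tut61}]\label{thm:nw}
If $y\ge0$ and $y(\delta(S))\ge\kappa>0$ for every cut, then there is a distribution on spanning trees $T$ with $\Pr[e\in T]\le2y_e/\kappa$ for every edge $e$.
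\end{theorem}

\begin{lemma}\label{lem:pack}
Suppose the capacities are positive integers bounded by a polynomial in $n$, and every cut has capacity at least $\tau/1.01$. In $\tO(D+\sqrt n)$ rounds one can compute $O(\log^2n)$ spanning trees such that, w.h.p., every cut of capacity less than $\tau$ $2$-respects one of them.
\end{lemma}

\subsection{Aggregation}

A \emph{part} is a named set of vertices that induces a connected subgraph of $G$. Each vertex knows the names of its parts. A collection of parts has \emph{low overlap} if every vertex is in polylogarithmically many of them. In an \emph{aggregation}, each vertex holds one value for each of its parts, and learns the sum or the minimum of the values in each of its parts. Broadcasting within a part is a special case. All names and values have polylogarithmic length.

\begin{lemma}[cf.~\cite{KP98,GH16}]\label{lem:agg}
An aggregation on a collection of parts of low overlap takes $\tO(D+\sqrt n)$ rounds.
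\end{lemma}

We also use the following. A spanning tree can be rooted in $\tO(D+\sqrt n)$ rounds. In the same time, each vertex can learn the sum of given values over its subtree, or over its ancestors including itself~\cite{KP98,GZ22}.

\subsection{Heavy Paths and Labels}\label{sec:heavy}

Every vertex $t$ that is neither the root nor a leaf selects a child $t^+$ with a largest subtree. The links from $t$ to $t^+$ partition the non-root vertices, and hence the tree edges, into \emph{heavy paths}. A \emph{segment} is a nonempty set of consecutive vertices of a heavy path.

Let $U(t)=T_t\setminus T_{t^+}$, and let $U(t)=\{t\}$ for a leaf. For a segment $I$ let $U(I)=\bigcup_{t\in I}U(t)$. This set induces a subtree, so it can serve as a part. Disjoint segments of one heavy path have disjoint sets $U(\cdot)$. For a whole heavy path $P$, the set $U(P)$ is the subtree of its top vertex. Every vertex lies in $U(P)$ for $O(\log n)$ heavy paths $P$.

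Number the vertices of each heavy path $0,1,2,\dots$ from the top. For $0\le h\le\ell$, a \emph{block of level $h$} is a segment consisting of all vertices of the path whose positions lie in an interval $[j2^h,(j+1)2^h)$, with $j$ an integer. If it consists of two blocks of level $h-1$, these are its \emph{halves}. Two distinct vertices of a heavy path lie in different halves of exactly one block. Every vertex lies in $U(K)$ for $O(\log^2n)$ blocks $K$.

Fix a preorder numbering of $T$, so that each subtree is an interval. The \emph{name} of a heavy path $P$ consists of its length and the interval $U(P)$. The name of a tree edge $t$ consists of the interval $T_t$, the interval $T_{t^+}$ if it exists, the name of its heavy path, and its position there. A segment is named by its path and its first and last positions. The \emph{label} of a vertex $v$ consists of its preorder number and the names of the $O(\log n)$ tree edges $t$ with $v\in U(t)$.

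\begin{claim}\label{cl:labels}
In $\tO(D+\sqrt n)$ rounds, every vertex learns its own label and the labels of its neighbors.
\end{claim}

From then on, a vertex that knows the name of $t$ can tell which of its incident edges cover $t$. A vertex that knows the name of $I$ can tell whether it, or any given neighbor, lies in $U(I)$.

\section{Reducing $k$-ECSS to its Relaxation}\label{sec:round}

\subsection{The Algorithm}

\begin{algorithm}[h]
\caption{Repeated sampling.}\label{alg:round}
\begin{algorithmic}[1]
\State $H\gets\{e: c_e=0\}$
\For{$\Theta(\log n)$ iterations}
\State Compute $x$ feasible for $H$ with $\cost_H(x)\le1.04\cdot\LP(H)$
\State Add each $e\notin H$ to $H$ independently with probability $\min\{1,2000\,x_e\}$
\EndFor
\State \Return $H$
\end{algorithmic}
\end{algorithm}

We run Algorithm~\ref{alg:round} independently $\Theta(\log n)$ times and keep the cheapest result. The coin of an edge is tossed by one of its endpoints.

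\subsection{Analysis}

A \emph{half-cut} of a spanning tree $T$ is a set of the form $E_t$ or $E_t\setminus E_{t'}$, where $t,t'$ are tree edges. A cut that $2$-respects $T$ is the disjoint union of at most two half-cuts. A \emph{trace} on $Y\subseteq E$ is a nonempty set $A\cap Y$, where $A$ is a half-cut. Equal sets count as one trace.

The next lemma says that half-cuts have linear shallow-cell complexity, in the terminology of~\cite{CGKS12}. Its second case uses the majority argument of~\cite{MN20}, and resembles the succinct representation of minimum cuts in~\cite{DG23}.

\begin{lemma}\label{lem:traces}
For every $Y\subseteq E$ and every integer $d\ge1$, there are at most $36|Y|d$ traces on $Y$ of size at most $d$.
\end{lemma}

\begin{proof}
We first note that for any set $Z$ of edges,
\begin{equation}\label{eq:laminar}
\text{there are at most $4|Z|$ distinct nonempty sets $E_t\cap Z$.}
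\end{equation}
Indeed, $E_t\cap Z$ is determined by the set of endpoints of $Z$ that lie in $T_t$. These sets form a laminar family on at most $2|Z|$ points, and such a family has at most $4|Z|$ nonempty members.

Fix one nonempty set $Z=E_t\cap Y$, together with a tree edge $t$ that defines it. By \eqref{eq:laminar}, it suffices to show that at most $9d$ nonempty sets of size at most $d$ have the form $Z$ or $Z\setminus E_{t'}$. If $|Z|\le2d$, then by \eqref{eq:laminar} there are at most $4|Z|+1\le9d$ sets of this form.

Suppose that $|Z|>2d$. Every edge of $Z$ has one endpoint in each component of $T-t$. Consider the tree edges $t'$ inside one of these components, and let $V_{t'}$ be the component of $T-t'$ that does not contain the edge $t$. Any two sets $V_{t'}$ are nested or disjoint. An edge of $Z$ covers $t'$ exactly when its endpoint in the chosen component lies in $V_{t'}$. If $|Z\setminus E_{t'}|\le d$, this holds for more than half of the edges of $Z$. So no two such sets $V_{t'}$ are disjoint, and the corresponding sets $Z\setminus E_{t'}$ form a chain. A chain has at most $d$ nonempty members of size at most $d$. The two components together give at most $2d$ sets.
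\end{proof}

Next we find a set that contains half of every badly sampled trace, but is unlikely to contain any given edge.

\begin{lemma}\label{lem:repair}
Fix $T$ and $X\subseteq E$, and color each edge of $X$ red independently with probability $1/2$. There is a set $B\subseteq X$, determined by $T$, $X$ and the coloring, with the following properties.
\begin{enumerate}
\item $\Pr[e\in B]\le1/1600$ for every $e\in X$.
\item If $A$ is a trace on $X$ with $|A|\ge400$ and at most $|A|/8$ red edges, then $|B\cap A|\ge|A|/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $e\in Y\subseteq X$, let $\rho_Y(e)$ be the sum of $\exp(-|A|/8)$ over the traces $A$ on $Y$ that contain $e$ and have size at least $200$. By Lemma~\ref{lem:traces},
\[
\sum_{e\in Y}\rho_Y(e)\le36|Y|\sum_{d\ge200}d^2\exp(-d/8)\le36|Y|\cdot10\cdot200^2\exp(-25)\le\frac{|Y|}{1600}.
\]
Here we used that each term of the series is at most $0.9$ times the previous one. Hence every nonempty $Y$ contains an edge with $\rho_Y(e)\le1/1600$. By repeatedly removing such an edge, we order $X$ as $e_1,e_2,\dots$ so that $\rho_{Y_i}(e_i)\le1/1600$, where $Y_i=\{e_i,e_{i+1},\dots\}$. This order does not depend on the coloring.

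Put $e_i$ in $B$ if some trace on $Y_i$ contains $e_i$, has size $d\ge200$, and has at most $d/4$ red edges. By Hoeffding's inequality, a fixed set of size $d$ has at most $d/4$ red edges with probability at most $\exp(-d/8)$. A union bound gives $\Pr[e_i\in B]\le\rho_{Y_i}(e_i)$, which is the first property.

For the second property, let $e_i$ be one of the first $\lceil|A|/2\rceil$ edges of $A$ in the order. Then $A\cap Y_i$ is a trace on $Y_i$ that contains $e_i$. Its size $d$ is at least $|A|/2\ge200$, and it has at most $|A|/8\le d/4$ red edges. So $e_i\in B$.
\end{proof}

\roundLem*

\begin{proof}
Let $L=\{e\notin H: x_e<1/2000\}$. Every edge outside $L$ belongs to $H\cup R$. Write $R_1=R\cap L$ and $\delta_L(S)=\delta(S)\cap L$, and let
\[
r(S)=k-|\delta(S)\setminus L|
\]
be the requirement left for the edges of $L$. Since $x$ is feasible and $x\le1$, we have $x(\delta_L(S))\ge r(S)$. We will construct a vector $z\in[0,1]^L$, depending on $R_1$, such that
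\begin{equation}\label{eq:goal}
\text{for every $S$, either }\ |R_1\cap\delta(S)|\ge r(S)\ \text{ or }\ z(\delta_L(S))\ge r(S),
\end{equation}
and $\Ex[z_e]\le0.9x_e$ for all $e\in L$. This proves the lemma. Indeed, the vector equal to $1$ on $H\cup R$ and to $z$ elsewhere is at least $z$ on all of $L$. By \eqref{eq:goal} it is feasible for $H\cup R$, and its cost is at most $\sum_{e\in L}c_ez_e$.

\paragraph{Step 1: Defining $z$.}
Let $y$ equal $x$ on $L$ and $1$ elsewhere. Then $y(\delta(S))\ge k$ for all $S$. Draw a spanning tree $T$ from the distribution of Theorem~\ref{thm:nw}, and let $R_2$ be a copy of $R_1$, with $T,R_1,R_2$ independent. Let $X=R_1\sd R_2$, and color an edge of $X$ red if it belongs to $R_1$. Conditioned on $T$ and $X$, the colors are independent and uniform. Let $B$ be the set from Lemma~\ref{lem:repair}, and define
\[
z_e=\frac45x_e+\frac1{25}\Pr[e\in B\mid R_1]\qquad(e\in L).
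\]
Clearly $z_e\in[0,1]$. Since $\Pr[e\in X]\le4000x_e$,
\[
\Ex[z_e]\le\frac45x_e+\frac1{25}\cdot\frac{4000x_e}{1600}=0.9x_e .
\]

\paragraph{Step 2: Verifying \eqref{eq:goal}.}
Fix $R_1$ and $S$, and write $r=r(S)$. We may assume that $|R_1\cap\delta(S)|<r$, so $r\ge1$. We may also assume that $\frac45x(\delta_L(S))<r$, since otherwise $z(\delta_L(S))\ge r$. Then
\[
y(\delta(S))=k-r+x(\delta_L(S))<k+r/4\le5k/4,
\]
and so $\Ex|T\cap\delta(S)|\le5/2$. A spanning tree meets every cut, which gives
\[
1+2\Pr[\,|T\cap\delta(S)|\ge3\,]\le5/2 .
\]
Thus $\delta(S)$ $2$-respects $T$ with probability at least $1/4$.

The variable $|R_2\cap\delta(S)|$ has mean $2000x(\delta_L(S))\ge2000r$, and its variance is at most its mean. By Chebyshev's inequality, it is at least $1000r$ with probability at least $1/2$. This event is independent of $T$, so both events hold with probability at least $1/8$.

When they hold, $|X\cap\delta(S)|\ge1000r-r\ge800r$. One of the at most two half-cuts that make up $\delta(S)$ therefore has a trace $A$ on $X$ with $|A|\ge400r$. This trace has fewer than $r\le|A|/8$ red edges. Lemma~\ref{lem:repair} gives $|B\cap\delta(S)|\ge200r$. Since $B\subseteq L$,
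\[
z(\delta_L(S))\ge\frac1{25}\,\Ex\bigl[\,|B\cap\delta(S)|\ \big|\ R_1\bigr]\ge\frac1{25}\cdot\frac18\cdot200r=r.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:reduction}
Suppose that Line 3 of Algorithm~\ref{alg:round} succeeds w.h.p. Then, w.h.p., the cheapest of $\Theta(\log n)$ independent runs is $k$-edge-connected and costs at most $65000$ times the optimum.
\end{theorem}

\begin{proof}
For the analysis, replace the output of Line 3 by an optimal solution whenever that line fails. W.h.p.\ this changes nothing. Let $H_i$ be the set $H$ after $i$ iterations. Lemma~\ref{lem:round} gives $\Ex[\LP(H_i)\mid H_{i-1}]\le0.936\,\LP(H_{i-1})$, and hence $\Ex[\LP(H_i)]\le0.936^i\,\LP(H_0)$.

Since $\LP(H_0)\le c(E)$ is polynomial in $n$, Markov's inequality shows that $\LP(H)<1$ at the end of a run, w.h.p. In that case $H$ is $k$-edge-connected. This holds for all runs simultaneously, w.h.p.

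The expected cost of one run is at most
\[
\sum_{i\ge0}2000\cdot1.04\cdot0.936^i\,\LP(H_0)=32500\,\LP(H_0).
\]
So each run costs at most $65000\,\LP(H_0)$ with probability at least $1/2$, and w.h.p.\ some run does.
\end{proof}

\section{Distributed Algorithm for the Relaxation}\label{sec:lp}

In this section we derive Theorem~\ref{thm:lp} from Theorem~\ref{thm:count}.

\subsection{The Algorithm}

Fix a constant $\eps\le\min\{1/100,\gamma/8\}$ such that $1/\eps$ is an integer. The algorithm has $M=O(\log n)$ \emph{epochs}. We choose $M$ to be a multiple of $1/\eps$ with $M\ge2/\eps$ and $c(E)(1+\eps)^{-\eps M}\le\eps/2$. Let $\lambda_j=(1+\eps)^j\lambda_0$, where $\lambda_0$ is a sufficiently large, polynomially bounded multiple of $\eps^{-M}$. Thus $\lambda_0,\dots,\lambda_M$ are integers with $O(\log n)$ bits. Let $c_{\max}\ge1$ be an upper bound on the costs.

Every edge $e\notin H$ has an integer \emph{weight} $w_e$, initially $\lambda_0$, which never decreases. During epoch $j$ we write $\lambda=\lambda_j$ and use
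\[
\omega_e=\begin{cases}\lambda&\text{if } e\in H,\\ \min\{w_e,\lambda\}&\text{if } e\notin H,\end{cases}
\qquad\qquad\tau=k\lambda .
\]
An edge is \emph{full} if $\omega_e=\lambda$, and \emph{open} otherwise. Algorithm~\ref{alg:lp} raises the weights until no cut is violated, at which point $\omega/\lambda$ is feasible for $H$. A \emph{step} is one execution of Lines 6 and 7. A \emph{phase} consists of the $4M$ steps for one value of $\theta$.

\begin{algorithm}[h]
\caption{Solving the relaxation.}\label{alg:lp}
\begin{algorithmic}[1]
\For{$j=1,\dots,M$}
\State Apply Lemma~\ref{lem:pack} to the current $\omega$ and $\tau$
\For{each resulting tree, and its families $\F=\F_0,\dots,\F_{\ell+1}$ in this order}
\For{$\theta=n^2,n^2/2,n^2/4,\dots$, ending with the first value $\theta\le1/c_{\max}$}
\For{$4M$ repetitions}
\State Compute the estimates $\tilde N_e$ for $\F$ by Theorem~\ref{thm:count}
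\State For every open edge $e$, set $a_e=\eps\tilde N_e/(\theta c_e)$ and $w_e\gets\lceil(1+a_e)w_e\rceil$
\EndFor
\EndFor
\EndFor
\State $x^j\gets\omega/\lambda_j$
\EndFor
\State \Return the cheapest $x^j$, or the indicator vector of $H$ if some $x^j$ has cost less than $1$
\end{algorithmic}
\end{algorithm}

\subsection{Analysis}

We assume that every call to Lemma~\ref{lem:pack} and Theorem~\ref{thm:count} whose hypotheses hold succeeds. This happens w.h.p. Within an epoch the capacities never decrease, so the set of violated cuts and the set of open edges can only shrink.

\begin{claim}\label{cl:clear}
Suppose that the families preceding $\F$ for the current tree contain no violated cut. While $\F$ is processed, $a_e\le2\eps$ in every step. Afterwards, $\F$ contains no violated cut.
\end{claim}

\begin{proof}
We show that at the start of the phase of $\theta$, every open edge has $N_e\le\theta c_e$. This implies $a_e\le\eps(1+\eps)\le2\eps$ throughout the phase. The statement holds for $\theta=n^2$, because $|\F|\le n^2$ and open edges have $c_e\ge1$.

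Suppose that at the end of the phase some open edge has $N_e>\theta c_e/2$. Then it was open and satisfied this inequality during the whole phase, so $a_e\ge\eps(1-\eps)/2\ge\eps/4$ in every step. Its weight is therefore at least $\lambda_0(1+\eps/4)^{4M}\ge\lambda_M$. This contradicts its being open, and proves the statement for the next phase.

After the last phase, every open edge has $N_e\le\theta c_e/2<1$, so $N_e=0$. A violated cut has fewer than $k$ full edges. As $G$ is $k$-edge-connected, it has an open edge. Hence no cut of $\F$ is violated.
\end{proof}

\begin{claim}
Every $x^j$ is feasible for $H$.
\end{claim}

\begin{proof}
At the start of epoch $j$, every cut has capacity at least $k\lambda_{j-1}=\tau/(1+\eps)$. For $j=1$ this follows from the connectivity of $G$. For $j>1$ it follows by induction, since increasing $\lambda$ does not decrease any capacity. So Lemma~\ref{lem:pack} applies, and every violated cut belongs to a family of one of the trees. By Claim~\ref{cl:clear}, applied to the families in order, no violated cut remains at the end of the epoch.
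\end{proof}

\begin{lemma}\label{lem:cost}
Some $j$ satisfies $\cost_H(x^j)\le(1+7\eps)\LP(H)+\eps$.
\end{lemma}

\begin{proof}
Let $x^*$ be an optimal solution, and consider the potentials
\[
\Phi=\sum_{e\notin H}c_ew_e,\qquad\Psi=\sum_{e\notin H}c_ex^*_e\ln(w_e/\lambda_0).
\]

\paragraph{One step.}
For a violated cut $\delta(S)\in\F$, let $r(S)$ be $k$ minus the number of its full edges. The open edges of this cut have total weight less than $\lambda r(S)$, because the cut is violated. Their total $x^*$-value is at least $r(S)$, because $x^*$ is feasible and $x^*\le1$. Let $\sigma$ be the sum of $r(S)$ over the violated cuts of $\F$. Summing over these cuts gives
\[
\sum_{e\text{ open}}N_ew_e\le\lambda\sigma,\qquad\sum_{e\text{ open}}N_ex^*_e\ge\sigma .
\]
Rounding up the weights adds at most $c(E)$ to $\Phi$. Also $\ln(1+a)\ge(1-\eps)a$ for $0\le a\le2\eps$. The increases of the potentials in the step thus satisfy
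\[
\Delta\Phi\le(1+\eps)\frac{\eps\lambda\sigma}{\theta}+c(E),\qquad\Delta\Psi\ge(1-\eps)^2\frac{\eps\sigma}{\theta},
\]
and hence
\begin{equation}\label{eq:step}
\frac{\Delta\Phi}{\lambda}\le\frac{1+\eps}{(1-\eps)^2}\,\Delta\Psi+\frac{c(E)}{\lambda_0}.
\end{equation}

\paragraph{All steps.}
A weight is updated only when it is at most $\lambda-1$, so no weight ever exceeds $(1+2\eps)\lambda_M\le(1+\eps)^{M+2}\lambda_0$. Hence $\Psi$ starts at $0$ and never exceeds $\eps(M+2)\LP(H)$. The number $s$ of steps is polylogarithmic in $n\lambda_0$, so we can choose $\lambda_0$ with $s\cdot c(E)/\lambda_0\le\eps^2/4$. Let $\Delta_j$ be the increase of $\Phi$ during epoch $j$, divided by $\lambda_j$. Summing \eqref{eq:step},
\begin{equation}\label{eq:total}
\sum_{j=1}^M\Delta_j\le\frac{1+\eps}{(1-\eps)^2}\,\eps(M+2)\LP(H)+\frac{\eps^2}4 .
\end{equation}

\paragraph{Choosing the epoch.}
Let $\phi_j$ be the value of $\Phi/\lambda_j$ at the end of epoch $j$. Then $\cost_H(x^j)\le\phi_j$, and
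\[
\phi_j\le c(E)(1+\eps)^{-j}+\sum_{i\le j}\Delta_i(1+\eps)^{i-j}.
\]
Average this over the $(1-\eps)M$ epochs with $j>\eps M$. Using $\sum_{j\ge i}(1+\eps)^{i-j}=(1+\eps)/\eps$, then \eqref{eq:total} and $1+2/M\le1+\eps$, we get
\[
\min_j\phi_j\le\frac\eps2+\frac{1+\eps}{\eps(1-\eps)M}\sum_{i=1}^M\Delta_i\le\Bigl(\frac{1+\eps}{1-\eps}\Bigr)^3\LP(H)+\eps\le(1+7\eps)\LP(H)+\eps.\qedhere
\]
\end{proof}

\lpThm*

\begin{proof}
If $\LP(H)=0$, then by Lemma~\ref{lem:cost} some $x^j$ costs less than $1$. We return the indicator vector of $H$, which is feasible and has cost $0$. Otherwise $\LP(H)\ge1$. Then every $x^j$ costs at least $1$, and the cheapest costs at most $(1+8\eps)\LP(H)$.

The algorithm makes polylogarithmically many calls to Lemma~\ref{lem:pack} and Theorem~\ref{thm:count}. The weights are updated locally by both endpoints, and the costs of the $x^j$ are summed on a BFS tree.
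\end{proof}

\section{The Structure of Violated Cuts}\label{sec:structure}

For this section and the next, fix a rooted spanning tree $T$, capacities $\omega$ and a threshold $\tau$. The families of Theorem~\ref{thm:count} are the following.
\begin{itemize}
\item $\F_0$ consists of the cuts with one tree edge.
\item For $1\le h\le\ell$, $\F_h$ consists of the cuts $\{a,b\}$ with $a$ and $b$ in different halves of a block of level $h$.
\item $\F_{\ell+1}$ consists of the cuts $\{a,b\}$ with $a$ and $b$ on different heavy paths.
\end{itemize}

\subsection{Cuts Between Two Segments}

\begin{definition}
A \emph{table} is a pair $(I,J)$ of disjoint segments such that some path in $T$ traverses all edges of $I$ and later all edges of $J$. Its rows are the edges of $I$, ordered by increasing distance from $J$. Its columns are the edges of $J$, ordered by increasing distance from $I$. The entry $(a,b)$ is the cut $\{a,b\}$.

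The table is \emph{clean} if no violated cut $\{t,t'\}$ has $t,t'\in I$ or $t,t'\in J$. It is \emph{linked} if $U(I)\cup U(J)$ induces a connected subgraph of $G$.
\end{definition}

The first statement below is the Monge property of~\cite{MN20}. The second is a use of posimodularity as in~\cite{KWY25}.

\begin{lemma}\label{lem:monge}
Let $a<a'$ be rows and $b<b'$ be columns of a table.
\begin{enumerate}
\item $\cut(a,b)+\cut(a',b')\le\cut(a,b')+\cut(a',b)$, with equality if the table is not linked.
\item If the table is clean, then $(a,b')$ and $(a',b)$ are not both violated.
\end{enumerate}
\end{lemma}

\begin{proof}
The edges $a',a,b,b'$ lie on a path in this order, and removing them splits $T$ into five components. Let $X_1$ be the component between $a'$ and $a$, let $X_2$ be the one between $a$ and $b$, and let $X_3$ be the one between $b$ and $b'$. Put $Y=X_1\cup X_2$ and $Y'=X_2\cup X_3$. The cuts $\{a',b\}$, $\{a,b'\}$, $\{a,b\}$ and $\{a',b'\}$ are $\delta(Y)$, $\delta(Y')$, $\delta(Y\cap Y')$ and $\delta(Y\cup Y')$, respectively. Counting the contribution of each edge gives
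\[
\cut(a',b)+\cut(a,b')=\cut(a,b)+\cut(a',b')+2\omega(X_1,X_3),
\]
where $\omega(X_1,X_3)$ is the total capacity of the edges between $X_1$ and $X_3$. We have $X_1=T_a\sd T_{a'}\subseteq U(I)$, and likewise $X_3\subseteq U(J)$. So the last term vanishes if the table is not linked. This proves the first statement.

By posimodularity, $\omega(\delta(Y))+\omega(\delta(Y'))\ge\omega(\delta(Y\setminus Y'))+\omega(\delta(Y'\setminus Y))$. The right side equals $\cut(a,a')+\cut(b,b')$, which is at least $2\tau$ in a clean table. This proves the second statement.
\end{proof}

Write $I_{<a}$ and $I_{>a}$ for the rows before and after $a$, and similarly for columns.

\begin{lemma}\label{lem:cross}
Let $a$ be a row of a clean table $(I,J)$, and let $b$ be a column that minimizes $\cut(a,b)$. Let $\Gamma$ be the set of rows whose entry in column $b$ is violated. Then every violated entry lies
\begin{itemize}
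\item in column $b$, in row $a$, or (if $\Gamma\ne\emptyset$) in row $\min\Gamma$ or row $\max\Gamma$; or
\item in $I_{<a}\times J_{<b}$ or $I_{>a}\times J_{>b}$.
\end{itemize}
If the table is not linked, the first alternative always holds.
\end{lemma}

\begin{proof}
Let $(a',b')$ be violated, with $a'\ne a$ and $b'\ne b$. Assume that it lies outside the two subtables, or that the table is not linked. In either case, Lemma~\ref{lem:monge}(1) gives
\[
\cut(a',b)+\cut(a,b')\le\cut(a',b')+\cut(a,b).
\]
Since $\cut(a,b)\le\cut(a,b')$, we get $\cut(a',b)\le\cut(a',b')<\tau$. Thus $a'\in\Gamma$.

If $b'>b$, then Lemma~\ref{lem:monge}(2) rules out a violated entry $(a'',b)$ with $a''>a'$, so $a'=\max\Gamma$. If $b'<b$, it rules out such an entry with $a''<a'$, so $a'=\min\Gamma$.
\end{proof}

\subsection{Cuts Between Different Heavy Paths}\label{sec:views}

There are too many pairs of heavy paths to form a table for each. We select a few partners for each segment.

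\begin{definition}
A \emph{view} is a triple $(I,Z,W)$ of one of three types.
\begin{enumerate}
\item[(i)] $I$ is a heavy path, $Z=V\setminus U(I)$, and $W=U(I)$.
\item[(ii)] $I$ and $I'$ are the two halves of a block, in either order, $Z=U(I')$, and $W=U(I\cup I')$.
\item[(iii)] $I=\{a\}$ is a single tree edge, and $Z=W=U(a)$.
\end{enumerate}
\end{definition}

We will look for partners of $I$ inside $Z$, and communicate inside $W$. The set $W$ is connected and contains $U(I)$. Every vertex lies in $W$ for $O(\log^2n)$ views.

Fix a view. For $a\in I$, let $E_a^Z$ be the set of edges that cover $a$ and have an endpoint in $Z$. Either $Z\subseteq T_a$ for all $a\in I$, or $Z\cap T_a=\emptyset$ for all $a\in I$. Hence each edge of $E_a^Z$ has exactly one endpoint in $Z$, and the sets $E^Z_a$ are monotone along $I$ with respect to inclusion. Each of these edges has an endpoint in $W$: its endpoint in $T_a$ for type (i), and its endpoint in $Z$ for the other types.

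For each integer $0\le i\le\log_2\omega(E)$, let $E^{(i)}$ be the largest set $E_a^Z$ of capacity less than $2^{i+1}$. If it exists and is nonempty, it defines three \emph{probes}. For $q=1,2,3$, the $q$-th probe is the first vertex $y$ in preorder such that the edges of $E^{(i)}$ whose endpoint in $Z$ is not later than $y$ have capacity at least $\frac q4\omega(E^{(i)})$.

A heavy path $Q$ is a \emph{candidate} of the view if $Q$ is disjoint from $I$, $U(Q)\subseteq Z$, and $U(Q)$ contains a probe. A view has $O(\log n)$ probes, and therefore $O(\log^2n)$ candidates.

\begin{lemma}\label{lem:candidate}
Suppose that $\F_0$ contains no violated cut. Let $(I,Z,W)$ be a view, and let $Q$ be a heavy path disjoint from $I$ with $U(Q)\subseteq Z$. If a cut $\{a,b\}$ with $a\in I$ and $b\in Q$ is violated, then $\cov(a,b)>0$ and $Q$ is a candidate of the view.
\end{lemma}

\begin{proof}
We have $\cut(a,b)<\tau\le\cov(b)$, so \eqref{eq:cut} gives $\cov(a,b)>\cov(a)/2$. An edge that covers both $a$ and $b$ has an endpoint in $T_b\subseteq Z$. So the edges of $E_a^Z$ whose endpoint in $Z$ lies in $T_b$ have capacity more than $\cov(a)/2\ge\omega(E_a^Z)/2$.

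Choose $i$ with $2^i\le\omega(E_a^Z)<2^{i+1}$. Then $E_a^Z\subseteq E^{(i)}$, and the edges above have capacity more than $2^{i-1}>\omega(E^{(i)})/4$. The set $T_b$ is a preorder interval, and an interval that carries more than a quarter of the capacity contains one of the three quartiles. Thus $T_b$, and with it $U(Q)$, contains a probe.
\end{proof}

We \emph{select} the following tables, each together with a part.
\begin{itemize}
\item For each view $(I,Z,W)$ of type (ii) or (iii) and each of its candidates $Q$, we select $(I,Q)$ with the part $W$.
\item Let $\{P,Q\}$ be an unordered pair of heavy paths, each of which is a candidate of the type (i) view of the other. If an edge of $G$ joins $U(P)$ and $U(Q)$, we select $(P,Q)$ with the part $U(P)\cup U(Q)$.
\end{itemize}
These pairs are indeed tables. In the first case, the subtree $U(Q)$ hangs from a vertex $v$ of the heavy path of $I$. Either $v$ is the lower endpoint of the only edge of $I$, or $v$ lies above or below all vertices of $I$. So all edges of $I$ lie on one side of $v$ along that path. In the second case, $U(P)$ and $U(Q)$ are disjoint subtrees, and we use the path between the bottom vertices of $P$ and $Q$.

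In both cases the part is connected and contains the sets $U(\cdot)$ of both segments. The parts have low overlap, by the bounds on the numbers of views and candidates.

\begin{lemma}\label{lem:once}
If $\F_0$ contains no violated cut, then every violated cut of $\F_{\ell+1}$ is an entry of exactly one selected table.
\end{lemma}

\begin{proof}
Let the cut be $\{a,b\}$, with $a$ and $b$ on heavy paths $P\ne Q$. The subtrees $U(P)$ and $U(Q)$ are disjoint or strictly nested.

Suppose they are disjoint. The only table that can contain the cut is the one for $\{P,Q\}$, because the other selected tables involve nested subtrees. By Lemma~\ref{lem:candidate}, each path is a candidate of the other's view, and some edge covers both $a$ and $b$. This edge joins $U(P)$ and $U(Q)$, so the table is selected.

Otherwise we may assume that $U(Q)\subsetneq U(P)$. Then $U(Q)\subseteq U(v)$ for a unique $v\in P$. A selected table containing the cut must come from a view of type (ii) or (iii) with $a\in I$ and $U(v)\subseteq Z$. There is exactly one such view. If $v=a$, it is the type (iii) view of $a$. If $v\ne a$, it is the type (ii) view given by the block whose halves separate $a$ from $v$. By Lemma~\ref{lem:candidate}, $Q$ is a candidate of this view.
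\end{proof}

\section{Counting the Violated Cuts}\label{sec:count}

We begin by computing the labels of Claim~\ref{cl:labels}. From there on, the algorithm uses polylogarithmically many aggregations on collections of low overlap, exchanges of polylogarithmic messages between neighbors, and one ancestor sum.

\subsection{Learning Rows and Columns}

\begin{lemma}\label{lem:line}
Suppose we are given pairs $(p,I)$, where $p$ is a tree edge and $I$ is a segment. Assume that the vertices of $U(I)$ know the names of $p$ and $I$, and that the sets $U(I)$, one for each pair, have low overlap. In $\tO(D+\sqrt n)$ rounds, for all pairs at once, every $t\in I$ learns $\cut(p,t)-\cut(p,t_I)$, where $t_I$ is the top of $I$. Within the same time bound, every tree edge $t$ learns $\cov(t)$.
\end{lemma}

\begin{proof}
Let $t,t^+\in I$. The sets $T_p\sd T_t$ and $T_p\sd T_{t^+}$ differ exactly on $U(t)$. So only edges with exactly one endpoint in $U(t)$ contribute to $\cut(p,t^+)-\cut(p,t)$. That endpoint computes the contribution from the name of $p$, its own label and the label of its neighbor. One aggregation in $U(t)$ gives the difference to $t$.

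It remains to take prefix sums of these differences along $I$. For each block $K$ that has two halves and meets $I$, we use the part $U(K\cap I)$ to sum the differences held by the vertices of $I$ in the upper half of $K$. A vertex $t$ adds up the results for the blocks in whose lower half it lies. This counts every vertex of $I$ above $t$ exactly once. The overlap grows by a factor of $O(\log n)$.

With $\emptyset$ in place of $T_p$, the same procedure gives $\cov(t)-\cov(t_P)$ along every heavy path $P$. Finally, $\cov(t_P)=\omega(\delta(U(P)))$ takes one aggregation in $U(P)$.
\end{proof}

A table $(I,J)$ is \emph{prepared} if it comes with a part $W\supseteq U(I)\cup U(J)$ whose vertices know the names of $I$ and $J$, and the position and capacity of one entry $(a_0,b_0)$.

In a prepared table we can \emph{evaluate} any row $a$, meaning that every $b\in J$ learns $\cut(a,b)$. First broadcast the names of $a$ and $b_0$ in $W$. Apply Lemma~\ref{lem:line} to $(b_0,I)$, and broadcast the values obtained by $a$ and $a_0$. Together with $\cut(a_0,b_0)$, they determine $\cut(a,b_0)$. Then apply Lemma~\ref{lem:line} to $(a,J)$, and broadcast the value obtained by $b_0$. Columns are evaluated symmetrically.

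\begin{lemma}\label{lem:prepare}
Let $1\le i\le\ell+1$, and suppose that $\F_0,\dots,\F_{i-1}$ contain no violated cut. In $\tO(D+\sqrt n)$ rounds we can prepare a collection of clean tables whose parts have low overlap. All their entries belong to $\F_i$, and every violated cut of $\F_i$ is an entry of exactly one of them.
\end{lemma}

\begin{proof}
\textbf{Case 1: $i\le\ell$.}
For each block $K$ of level $i$ with halves $I$ and $J$, take the table $(I,J)$ with the part $U(K)$. It is clean, since two edges in the same half define a cut of an earlier family. To learn an entry, apply Lemma~\ref{lem:line} to $(a,K)$, where $a$ is the top of $K$. Since $\cut(a,a)=0$, every $b\in J$ learns $\cut(a,b)$, and the top of $J$ broadcasts its value.

\medskip\noindent\textbf{Case 2: $i=\ell+1$.}
Take the selected tables of Section~\ref{sec:views}. They are clean because $\F_1,\dots,\F_\ell$ contain no violated cut, and Lemma~\ref{lem:once} gives the last assertion. We explain how to find and prepare them.

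Consider a view $(I,Z,W)$. Once the name of $a\in I$ is broadcast in $W$, every edge of $E_a^Z$ is recognized by an endpoint in $W$. If both endpoints are in $W$, we let the one in $Z$ account for the edge. One aggregation then gives $\omega(E_a^Z)$, or the capacity of those edges of $E_a^Z$ whose endpoint in $Z$ precedes a given preorder number. A binary search along $I$ finds each of the sets $E^{(0)},E^{(1)},\dots$, and binary searches over preorder numbers find the probes.

Each probe is an endpoint of an edge of some $E_a^Z$, so a vertex of $W$ knows its label and broadcasts it. The label lists all heavy paths $Q$ such that $U(Q)$ contains the probe. Let $P$ be the heavy path of $I$. Such a path $Q$ is a candidate exactly when $U(Q)\cap U(P)=\emptyset$, for type (i), or when $U(Q)\subsetneq U(P)$, for the other types. These conditions can be read from the names.

Next, every vertex sends its neighbors the candidate lists of the type (i) views whose part contains it. A vertex of $U(P)$ with a neighbor in $U(Q)$ now knows whether the table for $\{P,Q\}$ is selected. One aggregation per candidate informs all of $U(P)$, and the same happens in $U(Q)$. The path whose top comes first in preorder supplies the rows.

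Finally, for a selected table $(I,Q)$, let $a$ and $b$ be the tops of $I$ and $Q$, and broadcast their names in the part. Every edge covering $b$ has exactly one endpoint in $T_b=U(Q)$, which is contained in the part. So one aggregation gives $\cov(a,b)$. Together with $\cov(a)$ and $\cov(b)$ from Lemma~\ref{lem:line}, this gives $\cut(a,b)$ by \eqref{eq:cut}.
\end{proof}

\subsection{Listing the Violated Cuts}

The following recursive procedure handles a clean prepared table $(I,J)$ with part $W$. All decisions in Steps 1--3 are made known to all of $W$.
\begin{enumerate}
\item Evaluate the median row $a$, and find a column $b$ that minimizes $\cut(a,b)$.
\item Evaluate column $b$. If the set $\Gamma$ of Lemma~\ref{lem:cross} is nonempty, find and evaluate the rows $\min\Gamma$ and $\max\Gamma$.
\item Test whether the table is linked, that is, whether some vertex of $U(I)$ lies in $U(J)$ or has a neighbor there. If so, its \emph{children} are those of $(I_{<a},J_{<b})$ and $(I_{>a},J_{>b})$ that have at least one entry. Otherwise it has no children.
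\item \emph{List} each violated entry that lies in an evaluated row or column and is not in a child. If the entry lies in an evaluated row, its column is its \emph{holder} and its row is its \emph{pivot}. Otherwise its row is the holder and $b$ is the pivot.
\item For each child, evaluate one of its entries and broadcast it in $W$. Give the child the part $U(I)\cup U(J)$, and recurse.
\end{enumerate}

\begin{lemma}\label{lem:list}
Run on all tables of Lemma~\ref{lem:prepare} simultaneously, the procedure takes $\tO(D+\sqrt n)$ rounds. It lists every violated cut of $\F_i$ exactly once, and lists nothing else. The holder of a listed cut knows the names of both its tree edges. Each call has at most four pivots.
\end{lemma}

\begin{proof}
The children of a clean table are clean. They are prepared, because the part $U(I)\cup U(J)$ of a linked table is connected. By Lemma~\ref{lem:cross}, each violated entry of a table is either listed in Step 4 or lies in exactly one child, and never both. Induction and Lemma~\ref{lem:prepare} show that each violated cut is listed exactly once. The holder knows the capacity of the entry and the name of the pivot from the evaluation.

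A child has at most half as many rows as its parent, so the recursion has depth $O(\log n)$. Consider the calls at one depth that descend from one initial table. Their row segments are pairwise disjoint, and so are their column segments. A vertex therefore lies in $U(I)\cup U(J)$ for at most two of these calls, and in the parts of at most four calls at the next depth. All these sets are contained in the part of the initial table. Since the initial parts have low overlap, so do the sets used at each depth. We name a part by its initial table and its position in the recursion. Each depth takes a constant number of applications of Lemmas~\ref{lem:agg} and~\ref{lem:line}.
\end{proof}

\subsection{Computing Sketches}

We turn the list into counts with a random sign sketch~\cite{AMS99}. We use the following form of the Johnson--Lindenstrauss lemma, due to Achlioptas~\cite{Ach03}. Let $y$ be a fixed vector, let $0<\eps<1$, and let $A$ be a matrix with $q$ rows and independent uniform $\pm1$ entries. Then $\|Ay\|^2/q$ lies between $(1-\eps)\|y\|^2$ and $(1+\eps)\|y\|^2$, except with probability $2\exp(-\Omega(\eps^2q))$.

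\countThm*

\begin{proof}
If $i\ge1$, list the violated cuts of $\F_i$ by Lemmas~\ref{lem:prepare} and~\ref{lem:list}. If $i=0$, every tree edge $t$ learns $\cov(t)$ by Lemma~\ref{lem:line}, and is the holder of $E_t$ if this cut is violated.

Represent a listed cut by the vertex set $S=T_t$ or $S=T_a\sd T_b$. In the second case, the indicator function of $S$ can be written as
\[
\mathbf 1_S=\alpha\mathbf 1_{T_a}+\beta\mathbf 1_{T_b}.
\]
Here $\alpha=\beta=1$ if the two subtrees are disjoint. Otherwise the ancestor has coefficient $1$ and the descendant has coefficient $-1$. The holder knows these coefficients.

The holder of $S$ draws an independent uniform vector $\xi_S\in\{-1,1\}^q$, where $q=\Theta(\eps^{-2}\log n)$. Each tree edge $t$ keeps a vector $s_t$, initially zero. For $S=T_t$ we add $\xi_S$ to $s_t$. For $S=T_a\sd T_b$ we add $\alpha\xi_S$ to $s_a$ and $\beta\xi_S$ to $s_b$. The holder performs its own addition locally. The additions for a pivot are summed by one aggregation, in the part of the call that listed the cuts. As each call has at most four pivots, this stays within the time bound of Lemma~\ref{lem:list}.

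An ancestor sum now gives every vertex $v$ the vector
\[
\sketch(v)=\sum_{t:\,v\in T_t}s_t=\sum_S\mathbf 1_S(v)\,\xi_S .
\]
The endpoints of each edge $e=\{u,v\}$ exchange their sketches and set
\[
\tilde N_e=\|\sketch(u)-\sketch(v)\|^2/q .
\]
The vector $y=(\mathbf 1_S(u)-\mathbf 1_S(v))_S$ has entry $\pm1$ for the listed cuts that contain $e$, and entry $0$ for the others. Thus $\|y\|^2=N_e$. The difference of the sketches is $Ay$, where the columns of $A$ are the vectors $\xi_S$. Achlioptas's bound and a union bound over the edges complete the proof.
\end{proof}

\subsection{Putting Everything Together}

\mainThm*

\begin{proof}
Implement Line 3 of Algorithm~\ref{alg:round} by Theorem~\ref{thm:lp} with $\gamma=0.04$. The $\Theta(\log n)$ runs make $O(\log^2n)$ such calls in total, each taking $\tO(D+\sqrt n)$ rounds. Sampling takes one round, and the costs of the runs are compared on a BFS tree. Connectivity and the approximation ratio follow from Theorem~\ref{thm:reduction}.
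\end{proof}

\corPar*

\begin{proof}
We use \cite[Theorem 1.2]{KWY25}. For constant $\gamma$ and positive costs with polynomially bounded ratio, it gives w.h.p.\ a $(1+\gamma)$-approximate solution of
\[
\min\Bigl\{\sum_ec_ex_e:\ x\in[0,1]^E,\ x(\delta(S))\ge k\text{ for every cut}\Bigr\}
\]
with $\tO(m)$ work and polylogarithmic depth.

To implement Line 3 of Algorithm~\ref{alg:round}, take $\gamma=0.01$ and give each edge of $H$ the cost $\gamma/m$. Run the solver, and raise the result to $1$ on $H$. The vector obtained is feasible for $H$, and $\cost_H(x)\le(1+\gamma)(\LP(H)+\gamma)$. If $\LP(H)\ge1$, this is at most $1.04\,\LP(H)$. If $\LP(H)=0$, the cost is less than $1$. We detect this and use the indicator vector of $H$ instead. Theorem~\ref{thm:reduction} now applies.
\end{proof}

\appendix

\section{Missing Proofs from Section~\ref{sec:prelim}}\label{app}

The arguments here are standard. We include them because we need these particular formulations.

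\begin{proof}[Proof of Lemma~\ref{lem:pack}]
We combine sampling with greedy tree packing, following~\cite{Kar00,TK00}. Let $\kappa=\tau/1.01$. Regard each edge $e$ as $\omega_e$ parallel copies, and keep each copy independently with probability $p=\min\{1,c_0\log n/\kappa\}$, for a large constant $c_0$. Karger's sampling theorem~\cite{Kar99} states that when the minimum cut is at least $\kappa$, w.h.p.\ the sampled size of every cut is between $0.99$ and $1.01$ times its expectation. Put $\mu=0.99p\kappa=O(\log n)$. Then every cut has at least $\mu$ sampled copies, and every cut of capacity less than $\tau$ has at most $1.04\mu$.

Let $\hat m=\omega(E)+1$ and $N=\lceil30\mu\ln\hat m\rceil=O(\log^2n)$. Compute $N$ spanning trees of the sampled multigraph one after another. Each is an MST with respect to the current \emph{loads}, where the load of a copy is the number of earlier trees that use it. In the distributed implementation, each edge of $G$ offers its least loaded copy, and edges with no copy get a prohibitively large weight. So each tree takes $\tO(D+\sqrt n)$ rounds~\cite{KP98}.

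Let $\Lambda$ be the sum of $1.1^{\mathrm{load}}$ over all sampled copies. Initially $\Lambda\le\hat m$. Each tree is also an MST for the weights $1.1^{\mathrm{load}}$, so by Theorem~\ref{thm:nw} its weight is at most $2\Lambda/\mu$. Adding it multiplies $\Lambda$ by at most $1+0.2/\mu$. In the end, every load is therefore at most
\[
\frac{\ln\hat m+0.2N/\mu}{\ln1.1}\le\frac{2.5N}{\mu}.
\]
A cut of capacity less than $\tau$ thus contains at most $2.5\cdot1.04N<3N$ tree edges, counted over all $N$ trees. Some tree has at most two edges in it.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:agg}]
By low overlap, all parts can communicate over their internal edges simultaneously, with polylogarithmic slowdown. Let $s=\lceil\sqrt n\rceil$. Within each part, flood the smallest identifier for $s$ steps. A vertex that then disagrees with a neighbor in the part raises an alarm, and alarms are flooded for $2s$ steps.

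Suppose that a vertex $v$ hears no alarm. Then all vertices of the part within distance $2s+1$ of $v$ hold the same identifier, where distances are measured inside the part. They are all within distance $s$ of its owner, and hence within distance $2s$ of $v$. So they form the whole part, and there is no alarm anywhere in it.

Thus either the flooding has built a spanning tree of the part of depth at most $s$, or all vertices of the part hear an alarm. In the first case we aggregate on that tree. In the second case the part has more than $s$ vertices, so there are only $\tO(\sqrt n)$ such parts. We aggregate their values on a BFS tree of $G$, pipelined in order of their names, and broadcast the results. This takes $\tO(D+\sqrt n)$ rounds.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:labels}]
A subtree sum gives the sizes $|T_v|$. Each vertex then selects its heavy child locally. It also tells each child its offset in the preorder, which is one plus the total size of the earlier siblings' subtrees. Ancestor sums give each vertex its preorder number, its depth, and its \emph{rank}, defined as the number of its ancestors that are tops of heavy paths. Ranks are $O(\log n)$.

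Next we take an ancestor sum of vectors indexed by rank. The top of each heavy path $P$ writes its depth and the interval $U(P)$ in the coordinate of its rank, and all other entries are zero. Every vertex thereby learns the heavy paths $P$ for which it lies in $U(P)$, and its position on its own path. One aggregation in each $U(P)$ gives the length of $P$. After an exchange with its heavy child, every tree edge knows its name.

A vertex $v$ lies in $U(t)$ exactly when $t=v$, or $t$ is the parent of an ancestor of $v$ that is the top of a heavy path. So a second ancestor sum, in which each top writes the name of its parent (unless the parent is the root), completes the labels. They have $O(\log^2n)$ bits and are exchanged between neighbors in $O(\log n)$ rounds.
\end{proof}

\end{document}
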